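\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\q}{\mathfrak q}\newcommand{\dd}{\mathfrak d}\newcommand{\ee}{\mathfrak e}
\newcommand{\Nm}{\mathbf N}\newcommand{\FF}{\mathfrak F}\newcommand{\Sg}{\mathfrak S}
\newcommand{\cD}{\mathcal D}\newcommand{\cS}{\mathcal S}\newcommand{\cE}{\mathcal E}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cV}{\mathcal V}\newcommand{\cO}{\mathcal O}\newcommand{\sR}{\mathsf R}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\hgt}{ht}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
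\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Counting cusp forms without Arthur's trace formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brumley and Mili\'cevi\'c found the asymptotic number of cuspidal representations of $\GL_n$ over a number field with bounded analytic conductor, restricting to spherical archimedean components when $n\geq3$. We give a short proof of their theorem, with the same error term. It needs no estimates for weighted orbital integrals, intertwining operators or Rankin--Selberg $L$-functions. The continuous spectrum is bounded by counting Fourier coefficients, and the non-tempered spectrum by an inequality for power sums. As a by-product we obtain the asymptotic, without an error term, for all $n$ and all archimedean types.
\end{abstract}
\maketitle

How many cusp forms on $\GL_n$ have analytic conductor at most $Q$? The answer given by Brumley and Mili\'cevi\'c \cite{BM} rests on uniform estimates for both sides of Arthur's trace formula and on a stationary phase analysis of the non-tempered spectrum.

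This article takes a more direct route. Everything outside the cuspidal spectrum needs only to be bounded, and there is nearly a full power of the level to spare. With so much room, lattice point counting and linear algebra suffice.

\section{Introduction}

\subsection{The counting law}
Let $F$ be a number field of degree $d$, with ring of integers $\cO$ and adele ring $\A$. Let $G=\GL_n$, and let $A$ be the group of positive real scalars, embedded diagonally in $G_\infty=G(F\otimes\R)$. Put $G^1=A\backslash G_\infty\simeq\{g:|\det g|_\infty=1\}$ and $[G]=AG(F)\backslash G(\A)$. The \emph{universal family} $\FF$ consists of the cuspidal automorphic representations trivial on $A$. The analytic conductor of $\pi\in\FF$ is $\Nm\q(\pi)\,c(\pi_\infty)$, where $\q(\pi)$ is the arithmetic conductor and $c$ is the archimedean conductor of Iwaniec and Sarnak, recalled in \eqref{cond}.

The component $\pi_\infty$ has a discrete parameter $\delta_\pi$ in a countable set $\cD$ (Section \ref{arch}). For $\cS\subset\cD$, let $\FF_\cS(Q)$ be the set of $\pi\in\FF$ with $\delta_\pi\in\cS$ and analytic conductor at most $Q$. Give $K_f=G(\widehat\cO)$ volume $1$ and fix a Haar measure on $G^1$. Let $V=\vol[G]$, let $d\pi$ be the Plancherel measure of $G^1$, and put
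\[
\mathscr C_\cS=\frac{V}{n+1}\,\frac{\zeta_F^*(1)}{\zeta_F(n+1)^{n+1}}\int_{\delta_\pi\in\cS}c(\pi)^{-n-1}\,d\pi ,
\]
where $\zeta_F^*(1)$ is the residue of $\zeta_F$ at $1$. This is independent of the Haar measure, and it is the constant of \cite{BM}. Let $\cD_0=\cD$ if $n\leq2$, and let $\cD_0$ consist of the spherical parameter if $n\geq3$.

\begin{theorem}[Brumley--Mili\'cevi\'c]\label{main}
For $\cS\subset\cD_0$ and $Q\geq2$,
\[
|\FF_\cS(Q)|=\mathscr C_\cS\,Q^{n+1}+O_{F,n}\big(Q^{n+1}/\log Q\big).
\]
\end{theorem}

This is \cite[Theorem 1.1]{BM}, in the effective form given by Theorems 1.2 and 1.3 there. In a final section, on which nothing else depends, we show that the method also gives the Weyl--Schanuel law \cite[Conjecture 1]{BM} in general.

\begin{theorem}\label{full}
For every $F$ and $n$ we have $|\FF_\cD(Q)|\sim\mathscr C_\cD\,Q^{n+1}$ as $Q\to\infty$.
\end{theorem}

\subsection{The main auxiliary result}
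For an ideal $\q$ we write $q=\Nm\q$. Let $K_1(\q)\subset K_f$ consist of the matrices with last row congruent to $e_n=(0,\dots,0,1)$ modulo $\q$, and let $\varphi_n(\q)\leq q^n$ be its index. Let $B_R$ be the set of $g\in G^1$ such that all $g_v^{\pm1}$ have operator norm at most $e^R$. The Sobolev norm $\|f\|_*$ is defined in \S\ref{sob}.

\begin{theorem}\label{trace}
There are $\theta,C>0$ such that, for all $\q$, all $R\geq1$ and all smooth $f$ supported in $B_R$,
\begin{align}
\sum_{\pi\in\FF}\dim\pi_f^{K_1(\q)}\,\tr\pi_\infty(f)&=V\varphi_n(\q)f(1)+O\big(q^{n-\theta}e^{CR}\|f\|_*\big),\label{LM}\\
\sum_{\pi\in\FF}\dim\pi_f^{K_1(\q)}\,\|\pi_\infty(f)\|_{\rm HS}^2&\ll1+q^ne^{CR}\|f\|_2^2\log^{n-1}(2+\|f\|_*).\label{HS}
\end{align}
\end{theorem}

Part 2 deduces Theorem \ref{main} from Theorem \ref{trace}, and Part 3 proves Theorem \ref{trace}. Unlike Property (ELM) of \cite{BM}, which we do not reprove, \eqref{LM} loses a power of the archimedean parameters. The loss is harmless, because \eqref{HS} disposes of large parameters.

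\subsection{Relation to earlier work}
From \cite{BM} we keep the newform sieve, the evaluation of the main term, the choice $R\asymp\log Q$, and the use of two adjacent $K$-types when $n=2$. For $\GL_1$, and for $\GL_2$ over $\mathbb Q$, power savings are known for modified conductors \cite{BLM}.

Limit multiplicity formulas such as \eqref{LM} go back to DeGeorge and Wallach \cite{DW}. For $\GL_n$ and fixed $f$, Finis, Lapid and M\"uller \cite{FLM,FL} proved them with a power saving by means of Arthur's formula. Jana and Kamber \cite{JK} use that formula to bound Eisenstein series on compact sets. Our substitute combines two older ideas: a form is determined by its first few Fourier coefficients, as in Sturm's bound \cite{St}, and the Hecke eigenvalues of Eisenstein series are very constrained, as exploited by Lindenstrauss and Venkatesh \cite{LV}. We have not seen this combination elsewhere. Sobolev norms are used in the manner of Bernstein and Reznikov \cite{BR}.

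Approximating a sharp cutoff on the whole unitary dual, with a majorized error, is the scheme of Sauvageot \cite{Sa}. Our majorant comes from the most elementary form of Tur\'an's power sum principle \cite{Tu}, and it replaces Sections 9 and 10 of \cite{BM}.

\section{Outline of the proof}

To prove \eqref{LM} we integrate the kernel of $f$ along the diagonal of a large compact set. The terms $\gamma\neq1$ are small by a lattice point count, and cusp forms have little mass outside the set. The real task is to show that the non-cuspidal spectrum has little mass inside it.

Consider the example of $\Gamma_1(q)\backslash\mathbb H$. A point lying over a fixed compact part of the modular surface has a representative with $y\gg q^{-2}$. A function of bounded frequency is essentially determined there by about $q^2$ Fourier coefficients, which matches the volume. For an Eisenstein series, the $r$th coefficient with $(r,q)=1$ is the first one times
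\[
\sum_{ab=r}\chi_1(a)\chi_2(b)(a/b)^{it}.
\]
For $r\leq q^{O(1)}$ and bounded $t$, these functions of $t$ all lie very close to one space of dimension $q^\varepsilon$, and there are only $q^{1+\varepsilon}$ pairs $(\chi_1,\chi_2)$. So $q^{1+\varepsilon}$ linear conditions make an Eisenstein wave packet negligible on the compact set. The orthogonal complement of the solutions carries mass at most its dimension. Section \ref{eis} carries this out for $\GL_n$.

\part{Preliminaries}

\section{Global structures}

The letter $C$ denotes a positive constant depending only on $F$ and $n$, which may change from line to line. Implied constants may also depend on the auxiliary parameters $\varepsilon,\eta,N$, but $C$ never does. Let $K_\infty=\prod_{v\mid\infty}K_v$ be the standard maximal compact subgroup of $G_\infty$.

\subsection{Newforms}
Each $\pi\in\FF$ is generic and occurs once in the cuspidal spectrum \cite{Sha}. By \cite{JPSS,Re}, $\dim\pi_f^{K_1(\q)}$ is $d_n(\q/\q(\pi))$ if $\q(\pi)\mid\q$ and is $0$ otherwise. Here $d_n$ denotes the coefficients of $\zeta_F^n$. We write $\lambda_n$ for those of $\zeta_F^{-n}$.

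\subsection{Reduction theory}
Let $U$ be the upper unitriangular group. Fix a Siegel set $\Sg$ which maps onto $[G]$; see \cite[\S I.2]{MW2}. Its elements are $x=utak$, where $u$ runs over a compact set mapping onto $U(F)\backslash U(\A)$, $t$ runs over a compact set of diagonal matrices, $k\in K_\infty K_f$, and $a=\mathrm{diag}(a_i)$ has positive real entries with $\prod a_i=1$ and $a_i/a_{i+1}\gg1$. Then $a^{-1}x$ stays in a fixed compact set.

Put $\hgt(x)=\max_i(1,a_i/a_{i+1})$ and $\delta_B(x)=\prod_{i<j}(a_i/a_j)^d$. For $Y\geq1$ let $\Sg_Y=\{x\in\Sg:\hgt(x)\leq Y\}$, with image $[G]_Y$ in $[G]$. Haar measure is $\delta_B^{-1}\,du\,dt\,d^\times a\,dk$, so
\begin{equation}\label{siegel}
\int_{\Sg_Y}\delta_B\ll\log^{n-1}(2Y),\qquad\int_{\Sg\setminus\Sg_Y}\big(1+\delta_B\hgt^{-2}\big)\ll Y^{-1}.
\end{equation}
Fix an integer $D_0\geq1$ such that $D_0x_f^{\pm1}$ and $D_0\mathrm{Ad}(x_f)^{\pm1}$ are integral for all $x\in\Sg$. We write $\|g\|$ for the usual height on $G(\A)$. There are $O(Y^C)$ elements of $G(F)$ of height at most $Y$.

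\subsection{Sobolev norms}\label{sob}
Let $\Delta=1-\sum X_i^2$, for an orthonormal basis $X_i$ of the Lie algebra of $G^1$ adapted to the Cartan decomposition. In any unitary representation $\pi$, the operator $\Delta$ is self-adjoint and $\Delta\geq1$. There are an integer $l$ and continuous functions $g_1,g_2$ supported in $B_1$ such that
\begin{equation}\label{param}
\|D\phi\|\ll_D\|\Delta^{\deg D}\phi\|,\qquad\phi=\pi(g_1)\Delta^l\phi+\pi(g_2)\phi
\end{equation}
for smooth vectors $\phi$ and $D$ in the enveloping algebra. The first statement is in \cite{Ne}, and the second is the usual parametrix for the elliptic operator $\Delta^l$. Put $m=2l+1$ and $\|f\|_*=\|\Delta^m*f*\Delta^m\|_2$. If $f$ is supported in $B_R$, then \eqref{param} and Cauchy--Schwarz give
\begin{equation}\label{star}
\|f\|_\infty\ll\|f\|_*,\qquad\|\Delta^m\pi(f)\Delta^m\|\ll e^{CR}\|f\|_*.
\end{equation}

\section{Archimedean structures}\label{arch}

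We use the classification in \cite{Vo}. An irreducible generic unitary representation of $G_\infty$ is a full induced representation $\pi_{\delta,\nu}$. At each place the inducing blocks are of the following kinds, where $D_k$ is the discrete series of weight $k\geq2$.
\[
\begin{array}{c|c|c|c}
\text{group}&\text{representation}&\text{shifts in the }L\text{-factor}&\text{infinitesimal character}\\\hline
\R^\times&\sgn^\epsilon|\cdot|^{\nu_j}&\nu_j+\epsilon&\nu_j\\
\GL_2(\R)&D_k\otimes|\det|^{\nu_j}&\nu_j+(k\pm1)/2&\nu_j\pm(k-1)/2\\
\C^\times&(z/|z|)^k(z\bar z)^{\nu_j}&\nu_j+|k|/2&\nu_j\pm k/2
\end{array}
\]
The discrete parameter $\delta\in\cD$ records the $\epsilon$'s and $k$'s at each place, up to order. The continuous parameter is $\nu\in\C^b$, where $b$ is the number of blocks. It is unique up to the group $W_\delta$ of permutations of blocks with the same place and discrete datum. It satisfies $|\Re\nu_j|<1/2$ and is \emph{Hermitian}, meaning that $-\bar\nu\in W_\delta\nu$. The tempered representations are those with $\nu\in i\R^b$, and triviality on $A$ is a linear condition on $\nu$.

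Up to $O(1)$, the highest weight of the lowest $K_\infty$-type is the list of the $k$'s, padded with zeros. So if the infinitesimal character has size at most $Y\geq1$, then $\Delta$ has an eigenvalue $O(Y^2)$ in $\pi_{\delta,\nu}$.

If $s_{v1},\dots,s_{vn}$ are the shifts at $v$, the conductor is
\begin{equation}\label{cond}
c(\pi_{\delta,\nu})=c(\delta,\nu)=\prod_{v\mid\infty}\prod_{j=1}^n(1+|s_{vj}|)^{[F_v:\R]}.
\end{equation}
We use this formula for all $\nu\in\C^b$, and we give $\C^b$ the $\ell^1$ norm. Working block by block, we see that
\begin{equation}\label{cells}
c(\delta,\nu)\leq(1+\|\nu-\nu'\|)^{nd}c(\delta,\nu'),\qquad\sum_{\delta\in\cD}\sum_{\mu\in i\Z^b}c(\delta,\mu)^{-s}<\infty\quad(s>1).
\end{equation}
By Harish-Chandra's formula \cite{HC}, the Plancherel density is bounded by a constant times
\begin{equation}\label{density}
\prod_{v\mid\infty}\prod_{i<j}(1+|s_{vi}|+|s_{vj}|)^{[F_v:\R]}\leq c(\delta,\nu)^{n-1}.
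\end{equation}
Hence $\int c(\pi)^{-s}\,d\pi<\infty$ for $s>n$. We use the same notation at a single place.

\part{Proof of Theorem \ref{main}}

\section{Spectral localizers and test functions}

An entire function $h$ on $\C^b$ is \emph{Paley--Wiener of type $R$} if $h(\nu)\ll_{h,N}e^{R\|\Re\nu\|}(1+\|\nu\|)^{-N}$ for all $N$. In this section we build two such functions about each $\mu\in i\R^b$ and realize them as traces.

\subsection{The localizers}
Fix a smooth even function $\beta$ which is positive on $(-1,1)$ and zero elsewhere. Put $\widehat\beta(z)=\int\beta(w)e^{wz}\,dw$ and $\Phi(\nu)=\prod_j\widehat\beta(\nu_j)$, and normalize $\beta$ so that $\int_{i\R^b}\Phi=1$. Then $\Phi$ is Paley--Wiener of type $1$. Taking real parts in the integral defining $\widehat\beta$ shows that
\begin{equation}\label{Phi}
|\Phi(\nu)|\gg e^{\|\Re\nu\|/2}\qquad\text{if all }|\Im\nu_j|\leq1.
\end{equation}
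For $\delta\in\cD$, $\mu\in i\R^b$ and $R\geq1$, let $h_\mu(\nu)=|W_\delta|^{-1}\sum_{w\in W_\delta}\Phi(R(w\nu-\mu))$. This is a product over $v\mid\infty$ of invariant Paley--Wiener functions of type $O(R)$, and
\begin{equation}\label{decay}
h_\mu(\nu)\ll e^{CR\|\Re\nu\|}\max_{w\in W_\delta}(1+R\|w\nu-\mu\|)^{-N}\qquad\text{for all }N.
\end{equation}

\begin{lemma}\label{major}
There is a function $H_\mu$ with the properties just listed for $h_\mu$ which is non-negative at every Hermitian $\nu$, and which satisfies $H_\mu(\nu)\gg e^{2R\|\Re\nu\|}$ if in addition all $|\Im(\nu_j-\mu_j)|\leq1/R$.
\end{lemma}

\begin{proof}
It suffices to treat one place and take the product. Let $r=|W_\delta|$ and $L=2\cdot r!$. By Newton's identities, the first $r$ power sums of $x\in\C^r$ vanish together only at $x=0$. By homogeneity and compactness,
\begin{equation}\label{newton}
\sum_{k=1}^r|x_1^k+\dots+x_r^k|^{2L/k}\asymp\max_i|x_i|^{2L}.
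\end{equation}
Define
\[
P_k(\nu)=\sum_{w\in W_\delta}\Phi(R(w\nu-\mu))^k,\qquad H_\mu(\nu)=\sum_{k=1}^r\Big(P_k(\nu)\overline{P_k(-\bar\nu)}\Big)^{L/k}.
\]
Then $H_\mu$ is entire and invariant, and it satisfies \eqref{decay}. For Hermitian $\nu$ we have $P_k(-\bar\nu)=P_k(\nu)$, so $H_\mu(\nu)\asymp\max_w|\Phi(R(w\nu-\mu))|^{2L}$. Now apply \eqref{Phi}.
\end{proof}

\subsection{The test functions}
In the next lemma we work at one place $v\mid\infty$ and write $c=c(\delta,\mu)$.

\begin{lemma}\label{test}
Suppose that $n\leq2$ or that $\delta$ is spherical. Let $h$ be a $W_\delta$-invariant Paley--Wiener function of type $R\geq1$ such that $|h(\nu)|\leq C_N\max_w(1+\|w\nu-\mu\|)^{-N}$ for $\|\Re\nu\|\leq1$ and all $N$. There is $f\in C_c^\infty(G_v)$, supported where $\|g^{\pm1}\|\leq e^{CR}$, with the following properties.
\begin{enumerate}
\item For generic unitary $\pi$, the operator $\pi(f)$ has rank at most $2$. Its trace is $h(\nu)$ if $\pi=\pi_{\delta,\nu}$, and is $0$ if $\delta_\pi\neq\delta$.
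\item We have $\|f\|_2^2\ll c^{n-1/4}$, and $\|D*f*D'\|_2\ll c^{O(1)}$ for fixed $D,D'$ in the enveloping algebra. The constants depend on the $C_N$ but not on $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\delta$ is spherical, take $f$ from the spherical Paley--Wiener theorem \cite[Ch.~IV, Theorem 7.1]{He}. Plancherel's formula and \eqref{density} give $\|f\|_2^2\ll c^{n-1}$. Multiplying $f$ by a character of the determinant covers $n=1$, and also $n=2$ with two equal blocks.

Three cases with $n=2$ remain; see \cite[\S\S5--6]{JL} for the $K$-types. For principal series put $y=\nu_1+\nu_2$ and $z=\nu_1-\nu_2$, and for $D_j\otimes|\det|^\nu$ put $y=2\nu$ and $z=j-1$. Let $e$ be the idempotent projecting onto a line in an irreducible representation of the identity component $K_v^0$. Let $L$ be the Casimir operator of $\mathrm{SL}_2(F_v)$, normalized as below, plus any real constant. The wave kernel $\cosh(w\sqrt L)e$ is supported within distance $O(|w|)$ of $K_v$, by finite propagation speed \cite{CGT}; neither $e$ nor the constant affects the speed. Let $h'(y,z)$ be Paley--Wiener of type $O(R)$ and even in $z$. Fourier inversion then expresses $h'(y,\sqrt L)e$ through central translates of these kernels, so it is a function with the required support.

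When $\delta$ has two blocks, write $h=h_++zh_-$ with $h_\pm$ even in $z$.

\emph{Case $F_v=\R$, $\delta=(1,\sgn)$.} Let $L$ act by $z^2$, and let $e_k$ project onto $\mathrm{SO}(2)$-weight $k$. Among generic representations, only those with parameter $\delta$ contain weight $1$. Let $D_1'$ be the lowering operator followed by $\mathrm{diag}(-1,1)$. Suitably normalized, it acts on the line of weight $1$ by $z$. Take $f=(h_+(y,\sqrt L)+D_1'h_-(y,\sqrt L))e_1$. Again $\|f\|_2^2\ll c$.

\emph{Case $F_v=\R$, $\delta=D_k$.} Here $h$ is a function of $y$. Put $\alpha(z)=\widehat\beta(z)/\widehat\beta(k-1)$ and take $f=h(y)\alpha(\sqrt L)(e_k-e_{k-2})$. The weights $k$ and $k-2$ have equal multiplicities in every generic representation except the twists of $D_k$, which gives (1). The function $\alpha$ decays rapidly on $i\R$, uniformly in $k$, and $|\alpha(j-1)|\leq1$ for $2\leq j\leq k$. Thus $\|f\|_2^2\ll\sum_{j\leq k}j\ll c$.

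\emph{Case $F_v=\C$, $\delta=(k_1,k_2)$, $\ell=(k_1-k_2)/2>0$.} Let $e$ and $e'$ project onto lines in the $\mathrm U(2)$-types of highest weights $(k_1,k_2)$ and $(k_1-1,k_2+1)$, with $e'=0$ if $\ell=1/2$. A generic representation containing either type has parameter $(k_1',k_2')$ with the same sum and with $p=(k_1'-k_2')/2\in[0,\ell]$. It contains both types once if $p<\ell$, and only the first if $p=\ell$. The center of the enveloping algebra has elements acting by $(z\pm p)^2$. Hence it has elements $L$ and $L'$ acting by $z^2+p^2-\ell^2$ and $zp/\ell$. Then
\[
f=\big(h_+(y,\sqrt L)+L'h_-(y,\sqrt L)\big)(e-e')
\]
satisfies (1). On the tempered spectrum put $z=it$ and $s=(t^2+\ell^2-p^2)^{1/2}\geq|t|$. If $(y_0,z_0)$ corresponds to $\mu$, the scalar in parentheses is $O\big((1+|y-y_0|+|s-|z_0||)^{-N}\big)$. There are at most $\ell+1$ values of $p$, and the Plancherel density is a constant times $t^2+p^2$. The $t$ with $s_0\leq s\leq s_0+1$ have measure $O((1+s_0)^{1/2})$. Therefore $\|f\|_2^2\ll(1+\ell+|z_0|)^{7/2}\ll c^{7/4}$.

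In all cases $\pi(f)$ acts between $K$-types of size $O(c)$. Inserting $D$ and $D'$ therefore multiplies the integrand in Plancherel's formula by at most a fixed power of $c\cdot c(\pi)$. This gives the smoothness of $f$ and the last bound.
\end{proof}

Let $\delta\in\cD_0$ and $h\in\{h_\mu,H_\mu\}$. By \eqref{decay}, the lemma applies to $e^{-CR}$ times each local factor of $h$. Take the product over $v$ and integrate over $A$. This gives $f$ on $G^1$, supported in $B_{CR}$, for which $\pi(f)$ has bounded rank and
\begin{equation}\label{global}
\tr\pi_{\delta',\nu}(f)=\mathbf 1_{\delta'=\delta}\,h(\nu),\qquad\|f\|_2^2\ll e^{CR}c(\delta,\mu)^{n-1/4},\qquad\|f\|_*\ll e^{CR}c(\delta,\mu)^C.
\end{equation}

\section{From smooth to sharp counts}

We now count at a fixed level. Put
\[
\cN(\q,X)=\sum_{\substack{\pi\in\FF,\ \delta_\pi\in\cS\\c(\pi_\infty)\leq X}}\dim\pi_f^{K_1(\q)},\qquad\mathcal P(X)=\int_{\delta_\pi\in\cS,\ c(\pi)\leq X}d\pi,\qquad\rho=1+R\Big|\frac cX-1\Big|.
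\]

\begin{prop}\label{level}
Let $\cS\subset\cD_0$ and $X,R\geq1$. For every sufficiently large $N$,
\begin{align}
\cN(\q,X)&\ll q^nX^{n+7/8},\label{upper}\\
\cN(\q,X)-V\varphi_n(\q)\mathcal P(X)&\ll q^n\int\rho(\pi)^{-N}\,d\pi+q^{n-\theta}e^{CR}X^C.\label{asymp}
\end{align}
\end{prop}

\begin{proof}
Take $R=1$, $\mu\in i\Z^b$ and $h=H_\mu$ in \eqref{global}. If $\pi=\pi_{\delta,\nu}$ is unitary and all $|\Im(\nu_j-\mu_j)|\leq1$, then $1\ll\tr\pi(f)\ll\|\pi(f)\|_{\rm HS}$. By \eqref{HS}, the cusp forms with such a component contribute $O(q^nc(\delta,\mu)^{n-1/4+\varepsilon})$ to $\cN(\q,X)$. By \eqref{cells}, only $O(X^{1+\varepsilon})$ pairs $(\delta,\mu)$ are needed, and all have $c(\delta,\mu)\ll X$. This proves \eqref{upper}.

For \eqref{asymp}, fix $\delta\in\cS$ and regard $c$ and $\rho$ as functions on $\C^b$. The first inequality in \eqref{cells} implies
\begin{equation}\label{slow}
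\rho(\nu)\leq(1+R\|\nu-\nu'\|)^{nd}\rho(\nu').
\end{equation}
Integrating over $\mu\in i\R^b$, define
\[
h(\nu)=R^b\int_{c(\mu)\leq X}h_\mu(\nu)\,d\mu,\qquad H(\nu)=R^b\int\rho(\mu)^{-N}H_\mu(\nu)\,d\mu.
\]
We claim that
\begin{equation}\label{sandwich}
h(\nu)-\mathbf 1_{c(\nu)\leq X}\ll H(\nu)\quad(\nu\text{ Hermitian}),\qquad H(\nu)\ll\rho(\nu)^{-N}\quad(\nu\in i\R^b).
\end{equation}

The second bound follows from \eqref{decay} and \eqref{slow}. For the first, the invariance of $c$ lets us replace $h_\mu(\nu)$ by $\Phi(R(\nu-\mu))$ in the definition of $h$. A contour shift gives $R^b\int\Phi(R(\nu-\mu))\,d\mu=1$ for all $\nu\in\C^b$. Up to sign, the difference in \eqref{sandwich} is therefore this integral restricted to the $\mu$ for which $X$ separates $c(\mu)$ from $c(\nu)$. For such $\mu$ we have $\rho=1$ somewhere on the segment from $\mu$ to $\nu$, so $\rho(\nu)\leq(1+R\|\nu-\mu\|)^{nd}$. Hence the difference is $O(e^{R\|\Re\nu\|}\rho(\nu)^{-N})$. On the other hand, keep in $H(\nu)$ only the $\mu$ with all $|\Im(\nu_j-\mu_j)|\leq1/R$. Lemma \ref{major} and \eqref{slow} give
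\[
H(\nu)\gg e^{2R\|\Re\nu\|}(1+R\|\Re\nu\|)^{-ndN}\rho(\nu)^{-N}\gg e^{R\|\Re\nu\|}\rho(\nu)^{-N},
\]
which proves the claim.

For a $W_\delta$-invariant function $u$, put
\[
E_\delta(u)=\sum_{\pi\in\FF,\ \delta_\pi=\delta}\dim\pi_f^{K_1(\q)}u(\nu_\pi)-V\varphi_n(\q)\int_{\delta_\pi=\delta}u(\nu_\pi)\,d\pi.
\]
By \eqref{sandwich},
\[
E_\delta(\mathbf 1_{c\leq X})\ll q^n\int_{\delta_\pi=\delta}\rho^{-N}\,d\pi+|E_\delta(h)|+|E_\delta(H)|.
\]
Both $\mathbf 1_{c\leq X}$ and $\rho^{-N}$ are at most $(X/c)^B$ when $0\leq B\leq N$. So the last two terms, summed over $\delta$, are at most
\begin{equation}\label{rest}
R^{nd}X^B\sum_{\delta\in\cS}\int\big(|E_\delta(h_\mu)|+|E_\delta(H_\mu)|\big)c(\delta,\mu)^{-B}\,d\mu.
\end{equation}
By \eqref{LM}, \eqref{global} and Plancherel inversion, the expression in parentheses is $O(q^{n-\theta}e^{CR}c(\delta,\mu)^C)$. Take $B=C+2$ and use \eqref{cells}.
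\end{proof}

\section{Summing over the levels}\label{sum}

We now deduce Theorem \ref{main}. We may assume that $Q$ is large and that $\theta\leq1/(2d)$. The classical count of ideals gives
\begin{equation}\label{ideals}
\#\{\dd:\Nm\dd\leq y\}=\zeta_F^*(1)y+O(y^{1-\theta})\qquad(y\geq0).
\end{equation}
By M\"obius inversion of the formula for $\dim\pi_f^{K_1(\q)}$,
\[
|\FF_\cS(Q)|=\sum_{\Nm(\dd\ee)\leq Q}\lambda_n(\ee)\,\cN\big(\dd,Q/\Nm(\dd\ee)\big).
\]

\subsection{The main term}
Replacing $\cN(\dd,X)$ by $V\varphi_n(\dd)\mathcal P(X)$ gives
\[
V\int_{\delta_\pi\in\cS}\ \sum_{\Nm\q\leq Q/c(\pi)}(\lambda_n*\varphi_n)(\q)\,d\pi.
\]
The Dirichlet series of $\lambda_n*\varphi_n$ is $\zeta_F(s-n)\zeta_F(s)^{-n-1}$. So \eqref{ideals} gives, for all $y>0$,
\[
\sum_{\Nm\q\leq y}(\lambda_n*\varphi_n)(\q)=\sum_\ee\lambda_{n+1}(\ee)\sum_{\Nm\dd\leq y/\Nm\ee}\Nm\dd^n=\frac{\zeta_F^*(1)\,y^{n+1}}{(n+1)\zeta_F(n+1)^{n+1}}+O(y^{n+1-\theta}).
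\]
Since $\int c^{-s}\,d\pi$ converges for $s>n$, the main term is $\mathscr C_\cS Q^{n+1}+O(Q^{n+1-\theta})$.

\subsection{The error terms}
Fix $\ee$, and put $Q'=Q/\Nm\ee$ and $X=Q'/\Nm\dd$. Let $X_0\geq1$. For $X>X_0$ we use \eqref{upper} and $\mathcal P(X)\ll X^{n+7/8}$. These $\dd$ contribute
\[
\ll Q'^{\,n+7/8}\sum_{\Nm\dd<Q'/X_0}\Nm\dd^{-7/8}\ll Q'^{\,n+1}X_0^{-1/8}.
\]

For $X\leq X_0$ we use \eqref{asymp}. Its last term contributes $O(Q'^{\,n+1-\theta}e^{CR}X_0^C)$. In the other term we sum over $\dd$ under the integral, writing $y=Q'/c(\pi)$. By \eqref{ideals}, there are $O(y/R+((k+2)y)^{1-\theta})$ ideals with $k\leq R|\Nm\dd/y-1|<k+1$, and each has norm at most $(k+2)y$. Hence
\[
\sum_\dd\Nm\dd^n\big(1+R|\Nm\dd/y-1|\big)^{-N}\ll y^{n+1}/R+y^{n+1-\theta}.
\]
The integral over $\pi$ and the sum over $\ee$ both converge absolutely, so
\begin{equation}\label{final}
|\FF_\cS(Q)|-\mathscr C_\cS Q^{n+1}\ll Q^{n+1}\big(R^{-1}+X_0^{-1/8}+Q^{-\theta}e^{CR}X_0^C\big).
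\end{equation}
Taking $e^R=X_0=Q^{\theta/(4C)}$ proves Theorem \ref{main}, subject to Theorem \ref{trace}.\qed

\part{Proof of Theorem \ref{trace}}

\section{Bounding the geometric contributions}

Let $\cL=L^2([G])^{K_1(\q)}$, and let $\sR$ be the action of $G^1$ on it. In this section we estimate the kernel of $\sR(f)$ and the mass of cusp forms near infinity, and we prove \eqref{HS}.

\subsection{The kernel on the diagonal}
Put
\[
J_R(x)=\varphi_n(\q)\,\#\{1\neq\gamma\in G(F):x^{-1}\gamma x\in B_RK_1(\q)\}.
\]
If $f$ is continuous and supported in $B_R$, the kernel $k_f(x,y)=\varphi_n(\q)\sum_\gamma(f\otimes\mathbf 1_{K_1(\q)})(x^{-1}\gamma y)$ of $\sR(f)$ satisfies
\begin{equation}\label{kernel}
|k_f(x,x)-\varphi_n(\q)f(1)|\leq\|f\|_\infty J_R(x).
\end{equation}
Apply this to $f*f^*$. Bessel's inequality gives, for any orthonormal system $(\phi_i)$ in $\cL$,
\begin{equation}\label{bessel}
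\sum_i|\sR(f)\phi_i(x)|^2\leq\|f\|_2^2\,\big(q^n+J_{2R}(x)\big).
\end{equation}

\begin{lemma}\label{geom}
For $x\in\Sg$ we have $\int_{K_f}J_R(xk)\,dk\ll q^{n-1+\varepsilon}e^{CR}\delta_B(x)$. Consequently
\[
\int_{[G]_Y}J_R\ll q^{n-1+\varepsilon}e^{CR}\log^{n-1}(2Y).
\]
\end{lemma}

\begin{proof}
An element $\gamma$ contributes only if $\gamma'=x_f^{-1}\gamma x_f$ lies in $K_f$ and $x_\infty^{-1}\gamma x_\infty$ lies in $B_R$. Its contribution is then the number of unimodular row vectors modulo $\q$ fixed by $\gamma'$. Let $\dd$ be the largest divisor of $\q$ with $\gamma'\equiv1\bmod\dd$. By the theory of elementary divisors, $\gamma'$ fixes at most $q^{n-1}\Nm\dd$ vectors.

The $(i,j)$ entry of $\gamma-1$ lies in $D_0^{-1}\dd$, and its conjugates are $O(L_{ij})$ with $L_{ij}=e^Ra_i/a_j$. Distinct elements of $D_0^{-1}\dd$ are $\gg\Nm\dd^{1/d}$ apart, so the entry has $O(L_{ij}^d/\Nm\dd)$ possible \emph{non-zero} values. The number of $\gamma\neq1$ belonging to $\dd$ is therefore at most
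\[
\prod_{i,j}\big(1+CL_{ij}^d/\Nm\dd\big)-1\leq\frac1{\Nm\dd}\prod_{i,j}(1+CL_{ij}^d)\ll\frac{e^{CR}\delta_B(x)}{\Nm\dd}.
\]
Sum over the $O(q^\varepsilon)$ divisors $\dd$. The second statement follows from \eqref{siegel}.
\end{proof}

Combining \eqref{param} with \eqref{bessel}, we get for smooth vectors $\phi\in\cL$
\begin{equation}\label{point}
|D\phi(x)|^2\ll_D\big(q^n+J_2(x)\big)\|\Delta^{m-1+\deg D}\phi\|^2.
\end{equation}
The factor $q^n+J_2(x)$ is $O(q^n\|x\|^C)$ everywhere. On $\Sg$ it is $O(q^n\delta_B(x))$, by the lemma at level one.

\subsection{Cusp forms near infinity}
Let $\cV\subset\cL$ be a closed subspace which reduces $\Delta$. Put
\[
\kappa_\cV(x)=\sup_{0\neq\phi\in\cV}\frac{|\phi(x)|^2}{\|\Delta^m\phi\|^2}=\sum_i|\Delta^{-m}\phi_i(x)|^2,
\]
where $(\phi_i)$ is an orthonormal basis of $\cV$. This is additive in $\cV$, and its integral is $\tr(\Delta^{-2m}|_\cV)$. If $\cV$ is $G^1$-invariant, then by \eqref{star} the kernel of $\sR(f)|_\cV$ satisfies
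\begin{equation}\label{kV}
k_f^\cV(x,x)\ll e^{CR}\|f\|_*\,\kappa_\cV(x).
\end{equation}

\begin{lemma}\label{cusp}
For the cuspidal subspace and $Y\geq1$,
\[
\int_{[G]\setminus[G]_Y}\kappa_{\rm cusp}\ll\min\big(q^{n+2}/Y,\ q^n/Y+q^{n-1+\varepsilon}\big),\qquad\int_{[G]}\kappa_{\rm cusp}\ll q^n.
\]
\end{lemma}

\begin{proof}
Let $x\in\Sg$ have $\hgt(x)=a_i/a_{i+1}>Y$, and let $U'$ be the abelian unipotent radical of type $(i,n-i)$. For cuspidal $\phi$, the function $u\mapsto\phi(ux)$ on $U'(F)\backslash U'(\A)$ has mean zero and is invariant under $U'(D_0q\widehat\cO)$. It is thus a function on a real torus of diameter $O(q)$. Now $\mathrm{Ad}(x^{-1})$ has norm $O(1/\hgt(x))$ on the Lie algebra of $U'$. Also, every $ux$ is $U(F)$-equivalent to a point of $\Sg$ with the same $a$. The mean value theorem and \eqref{point} give
\[
\kappa_{\rm cusp}(x)\ll(q/\hgt(x))^2q^n\delta_B(x),
\]
and \eqref{siegel} gives the bound $q^{n+2}/Y$. For the other two bounds, use this one outside $[G]_{q^{n+2}}$. Inside, use $\kappa_{\rm cusp}\ll q^n+J_2$, Lemma \ref{geom} and \eqref{siegel}.
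\end{proof}

\begin{proof}[Proof of \eqref{HS}]
The left side is $\int_{[G]}\sum_i|\sR(f)\phi_i|^2$, for an orthonormal basis $(\phi_i)$ of the cuspidal subspace. On $[G]_Y$ apply \eqref{bessel} and Lemma \ref{geom}. Outside, the integrand is at most $\|\Delta^m\sR(f)\|^2\kappa_{\rm cusp}$. By \eqref{star} and Lemma \ref{cusp}, this part is $O(1)$ for $Y=q^{n+2}(2+e^{CR}\|f\|_*)^2$.
\end{proof}

\section{Bounding the Eisenstein contribution}\label{eis}

Let $\cE$ be the orthogonal complement of the cusp forms in $\cL$. Fix $0<\eta\leq1$ and put $M=q^\eta$. Let $\cE_M\subset\cE$ be the spectral subspace on which $\Delta\leq M$. The aim of this section is the following result, in which it matters that $C$ does not depend on $\eta$.

\begin{prop}\label{sturm}
For large $q$, the space $\cE_M$ has a closed subspace $\cE'$ of codimension $O(q^{n-1}M^C)$ such that $\phi(x)\ll\|\phi\|$ for all $\phi\in\cE'$ and $x\in[G]_M$.
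\end{prop}

\begin{proof}[Deduction of \eqref{LM}]
The left side of \eqref{LM} is $\int_{[G]}k_f^{\rm cusp}(x,x)\,dx$. For bounded $q$ the claim follows from \eqref{kV} and Lemma \ref{cusp}. Otherwise write the integral as
\[
\int_{[G]_M}k_f-\int_{[G]_M}k_f^\cE+\int_{[G]\setminus[G]_M}k_f^{\rm cusp}.
\]
Extend an orthonormal basis of $\cE'$ to an orthonormal basis $(\phi_i)$ of $\cE_M$. Since $\Delta\geq1$, we have $\kappa_{\cE_M}\leq\sum|\phi_i|^2$. The vectors in $\cE'$ together contribute $O(1)$ at each point of $[G]_M$. Each of the others contributes at most $1$ to the integral. On the complement of $\cE_M$ in $\cE$, \eqref{point} gives $\kappa\ll M^{-2}(q^n+J_2)$. Thus
\[
\int_{[G]_M}\kappa_\cE\ll q^{n-1}M^C+q^nM^{-2}.
\]
Apply \eqref{kV} to the second and third integrals, using Lemma \ref{cusp} for the third. Apply \eqref{kernel}, Lemma \ref{geom} and \eqref{siegel} to the first. The result is $V\varphi_n(\q)f(1)$, with error
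\[
O\big(e^{CR}\|f\|_*\,(q^{n-1+\varepsilon}M^C+q^nM^{-1})\big).
\]
A small choice of $\eta$ completes the proof of Theorem \ref{trace}.
\end{proof}

It remains to prove Proposition \ref{sturm}. We may assume $n\geq2$, since otherwise $\cE=0$. Let $N$ be large in terms of $\eta$. Factors $q^\varepsilon$ will be absorbed into $M$.

\subsection{Hecke operators on $\cE_M$}
Let $\psi$ be the standard character of $F\backslash\A$, and let $S$ be the set of primes dividing $\q$ or the different. Let $t=\mathrm{diag}(t_i)$ have finite idelic entries, trivial at $S$, with $t_n$ and all $t_i/t_{i+1}$ integral. Write $|t|$ for the norm of the ideal $(\det t)$. Let $T_t$ be the Hecke operator whose Satake transform at each $\mathfrak p\notin S$ is the Schur polynomial of the partition $(\mathrm{ord}_{\mathfrak p}t_i)_i$.

\begin{lemma}\label{hecke}
There is a family of $O(q^{n-1}M^C)$ bounded operators $\Pi_\iota$ on $\cE_M$ with the following property. For every $t$, some $T_t'$ in their span satisfies $\|T_t'\|\ll|t|^C$ and $\|T_t-T_t'\|\ll|t|^CM^{-N}$ on $\cE_M$.
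\end{lemma}

\begin{proof}
By Langlands' spectral decomposition \cite{MW2,MW1}, $\cE$ is a direct integral of spaces $\pi^{K_1(\q)}$. Each $\pi$ is a subquotient of the representation induced from $\sigma_1|\det|^{s_1}\otimes\dots\otimes\sigma_r|\det|^{s_r}$, where $r\geq2$, $\sigma_i$ lies in the universal family of $\GL_{n_i}$, and $|\Re s_i|\leq n$. We count the tuples $\sigma=(\sigma_i)$ which contribute to $\cE_M$.

First, $\prod_i\q(\sigma_i)$ divides $\q$. This is a local statement, and by induction it suffices to consider two blocks. Suppose a vector fixed by $K_1(\mathfrak p^e)$ in the induced representation is non-zero at $k\in G(\cO_{\mathfrak p})$. Write $e_nk^{-1}=(x,y)$, and let $j\leq e$ be maximal with $x\equiv0\bmod\mathfrak p^j$. The value at $k$ is fixed by the Levi components of all integral block triangular matrices which fix $(x,y)$ modulo $\mathfrak p^e$. These act by $(x,y)\mapsto(xg_1,xu+yg_2)$, so the pairs $(g_1,g_2)$ which occur form a conjugate of $K_1(\mathfrak p^{e-j})\times K_1(\mathfrak p^j)$. The claim follows.

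Second, \eqref{param} applied to generators of the center of the enveloping algebra shows that $\pi_\infty$ has infinitesimal character $O(M^C)$. Its entries are those of the $\sigma_i$ shifted by $s_i$, and the entries for each $\sigma_i$ sum to zero. Hence $s_i$ and the infinitesimal character of $\sigma_i$ are $O(M^C)$. By Section \ref{arch}, $\Delta$ has an eigenvalue $O(M^C)$ in $\sigma_i$. Lemma \ref{cusp} for $\GL_{n_i}$ bounds the cuspidal trace of a fixed negative power of $\Delta$, and so allows $O(\Nm\q_i^{n_i}M^C)$ such $\sigma_i$ of conductor $\q_i$. Since $n_i\leq n-1$, there are $O(q^{n-1}M^C)$ tuples $\sigma$.

For fixed $\sigma$, the eigenvalue of $T_t$ is an entire function of $s$. By the trivial bound for Satake parameters, it is $O(|t|^C)$ for $|\Re s_i|\leq n+2$. Partition the range of $s$ into $O(M^C)$ cubes of side $1/M$. On each cube, Cauchy's estimates show that the eigenvalue is within $O(|t|^CM^{-N})$ of a polynomial of degree less than $N$. Let $\Pi_\iota$ run over the operators on the direct integral which select one $\sigma$ and one cube, and multiply by one monomial in $s$ of degree less than $N$.
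\end{proof}

\subsection{The Fourier expansion}
Let $P\subset G$ be the stabilizer of $e_n$. For $1\leq j\leq n$, let $U_j\subset U$ consist of the matrices whose upper left block of size $j-1$ is the identity, and put $H_j=\GL_{j-1}\ltimes U_j$. Define
\[
\phi_j(g)=\int_{U_j(F)\backslash U_j(\A)}\phi(ug)\,\overline{\psi(u_{j,j+1}+\dots+u_{n-1,n})}\,du.
\]
Thus $\phi_1$ is the Whittaker function of $\phi$. Expand along the columns from right to left, as in \cite{Sha}, but keep the constant terms. This gives
\begin{equation}\label{fourier}
\phi(g)=\sum_{j=1}^n\ \sum_{\gamma\in H_j(F)\backslash P(F)}\phi_j(\gamma g).
\end{equation}
For $\phi\in\cE_M$ the estimates below show that the series converges absolutely. By \eqref{point},
\begin{equation}\label{band}
D\phi_j(g)\ll_Dq^C\|g\|^CM^{\deg D}\|\phi\|\qquad(\phi\in\cE_M).
\end{equation}

\begin{lemma}\label{trunc}
There are finite sets $\mathcal T_1,\dots,\mathcal T_n\subset G(\A_f)$ and a set $\mathcal Y\subset G_\infty$, all consisting of elements of height $O(q^C)$, such that
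\[
|\phi(x)|\ll\|\phi\|+q^C\max_j\ \sup_{t\in\mathcal T_j,\ y\in\mathcal Y}|\phi_j(ty)|\qquad(\phi\in\cE_M,\ x\in[G]_M).
\]
They can be chosen so that:
\begin{enumerate}
\item $\mathcal Y$ is covered by $O(M)$ left translates of a fixed compact set;
\item $|\mathcal T_j|\ll q^{n-1}M^C$ for $j\geq2$;
\item the elements of $\mathcal T_1$ are diagonal with bounded denominators, and $t_n$ and all $t_i/t_{i+1}$ are integral outside $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Choosing a representative.} Let $x\in\Sg_M$. The entries of $x_\infty^{\pm1}$ are $O(M^n)$. Choose $\xi\in F^n$ with $\xi x_f\in e_n+\q\widehat\cO^n$. We may alter each coordinate of $\xi$ by an element of $D_0\q$, so we may assume that all their conjugates are $O(q^{1/d})$. Take $\gamma_0\in G(F)$ with last row $\xi$, and apply \eqref{fourier} at $g=\gamma_0x$.

At $\mathfrak p\mid\q$ we have $\gamma g\in P(F_{\mathfrak p})K_1(\q)_{\mathfrak p}$. Use the Iwasawa decomposition, in $P$ at these primes and in $G$ elsewhere, and then reduction theory for $\GL_{j-1}$. It follows that each coset in \eqref{fourier} has a representative with
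\[
\gamma g=u\,t\,\omega\,k,\qquad u\in U_j(\A),\quad t=\mathrm{diag}(t_i),\quad k\in K_\infty K_1(\q).
\]
Here $\omega$ lies in a fixed compact subset of $\GL_{j-1}(\A)$, and $t_1\gg\dots\gg t_{j-1}$ are positive reals. The last row of $\gamma g$ is $\xi x$. So $t_n$ is integral at the finite places, and $|t_{n,v}|\ll q^{1/d}M^n$ for $v\mid\infty$, where $|\cdot|$ is the ordinary modulus. Put
\[
\Lambda=\max\big(1,\ |t_{i,v}/t_{i+1,v}|:j\leq i<n,\ v\mid\infty\big).
\]

\emph{Locating the non-zero terms.} For $i\geq j$, the root subgroup in position $(i,i+1)$ commutes with $\omega$, and its integral points lie in $K_1(\q)$. So $\phi_j(\gamma g)=0$ unless $t_i/t_{i+1}$ lies in the inverse different at each finite place. Assume this. Then the ideals $\mathfrak t_j,\dots,\mathfrak t_n$ defined by $t_j,\dots,t_n$ have bounded denominators.

Let $w_i$ be the exterior product of rows $i,\dots,n$ of $\gamma\gamma_0$. It is a non-zero rational vector, so by the product formula the adelic norm of $w_ix$ is $\gg M^{-C}$. That is,
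\begin{equation}\label{wedge}
|t_i\cdots t_n|_\A\gg M^{-C}\qquad(1\leq i\leq n).
\end{equation}
For $i\geq j$ we have $|t_{i,v}|\ll q^{1/d}(M\Lambda)^n$. Together with \eqref{wedge} for $i=j$, this gives the key inequality
\begin{equation}\label{key}
\Nm(\mathfrak t_j\cdots\mathfrak t_n)\ll q^{n-j+1}(M\Lambda)^C,
\end{equation}
and also $|t_{i,v}|\gg(q\Lambda)^{-C}$ for $i\geq j$. Next, $|\det t|_\A\asymp1$. If $j\geq2$, then \eqref{wedge} for $i=2$ shows that $t_1,\dots,t_{j-1}\ll M^C$, while their product is $\gg(q\Lambda)^{-C}$. Altogether $\|t\|\ll(q\Lambda)^C$.

\emph{Truncating the series.} The coset of $\gamma$ is determined by $w_j,\dots,w_n$. These vectors have bounded denominators, and their conjugates are $O((q\Lambda)^C)$. So there are $O((q\Lambda_0)^C)$ non-zero terms with $\Lambda\leq\Lambda_0$.

Suppose $\Lambda>1$. Differentiating $\phi_j$ at $\gamma g$ along $\mathrm{Ad}(k^{-1})$ of a suitable unit root vector multiplies it by a scalar of size $\asymp\Lambda$. Doing this $N$ times and using \eqref{band}, we get
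\[
\phi_j(\gamma g)\ll(q\Lambda)^C(M/\Lambda)^N\|\phi\|.
\]
Summed dyadically, the terms with $\Lambda>M^2$ contribute $O(\|\phi\|)$, since $N$ is large in terms of $\eta$. There remain $O(q^C)$ terms, each of modulus $|\phi_j(t\omega k_\infty)|$.

Let $\mathcal Y$ consist of all the archimedean parts $t_\infty\omega_\infty k_\infty$ which occur in these terms as $x$ varies. Let $\mathcal T_j$ consist of representatives modulo $K_1(\q)$ for the finite parts $t_f\omega_f$. Property (1) holds because $\log|t_{i,v}|\ll\log q$, and (3) has been shown. Since $t_n=1$ at the primes dividing $\q$, the class of $t_f\omega_f$ is determined by $\mathfrak t_j,\dots,\mathfrak t_n$ up to $O(1)$ choices. So (2) follows from \eqref{key} and the divisor bound.
\end{proof}

\subsection{Proof of Proposition \ref{sturm}}
Choose an $M^{-2}$-net in $\mathcal Y$ for a left-invariant metric, with $O(M^C)$ points. Let $t\in G(\A_f)$ have height $O(q^C)$. Call $\phi\in\cE_M$ \emph{flat at $(j,t)$} if $y\mapsto\phi_j(ty)$ vanishes to order $N$ at every point of the net. This amounts to $O(M^C)$ continuous linear conditions. By Taylor's formula and \eqref{band}, it implies
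\begin{equation}\label{flat}
\phi_j(ty)\ll q^CM^N\cdot M^{-2N}\|\phi\|=q^CM^{-N}\|\phi\|\qquad(y\in\mathcal Y).
\end{equation}

Factor each $t\in\mathcal T_1$ as $t_St^S$, its parts at $S$ and outside $S$. There are $O(q^\varepsilon)$ ideals supported on $S$ with bounded denominator and norm $O(q^C)$. So, modulo $K_1(\q)$, there are $O(q^\varepsilon)$ possibilities for $t_S$. Let $\cE'$ consist of the $\phi\in\cE_M$ such that
\begin{enumerate}
\item[(a)] $\phi$ is flat at $(j,t)$ for all $j\geq2$ and $t\in\mathcal T_j$;
\item[(b)] $\Pi_\iota\phi$ is flat at $(1,t_S)$ for all $\iota$ and all $t_S$.
\end{enumerate}
By Lemmas \ref{hecke} and \ref{trunc}, $\cE'$ has codimension $O(q^{n-1}M^C)$.

Let $\phi\in\cE'$. Then \eqref{flat} holds for $j\geq2$ and $t\in\mathcal T_j$. For $j=1$ we use Shintani's formula \cite{Shi} in the form
\[
\phi_1(t^St_Sy)=\delta_B(t^S)^{1/2}\,(T_{t^S}\phi)_1(t_Sy),
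\]
where $\delta_B(t^S)\leq1$ is the modular character. This form does not require $\phi$ to be an eigenfunction. Indeed, Shintani's computation shows that the elementary Hecke operators act on the normalized diagonal values of any unramified Whittaker function by Pieri's rule.

Now write $T_{t^S}\phi=T'_{t^S}\phi+(T_{t^S}-T'_{t^S})\phi$. The first summand is flat at $(1,t_S)$ by (b), and its norm is $O(q^C\|\phi\|)$. The second has norm $O(q^CM^{-N}\|\phi\|)$. Applying \eqref{flat} to the first and \eqref{band} to the second gives $\phi_1(ty)\ll q^CM^{-N}\|\phi\|$. As $N$ is large in terms of $\eta$, Lemma \ref{trunc} gives $\phi(x)\ll\|\phi\|$ on $[G]_M$.\qed

\medskip
The proof of Theorem \ref{main} is now complete.

\part{A complement}

\section{Removing the spherical hypothesis}

The restriction to $\cD_0$ entered only through Lemma \ref{test}. To prove Theorem \ref{full} we replace that lemma by two published results.
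\begin{enumerate}
\item[(CD)] For every $\delta$ and every $W_\delta$-invariant Paley--Wiener function $h$, there is $f\in C_c^\infty(G_\infty)$ whose trace on the induced representation $\pi_{\delta',\nu}$ is $\mathbf 1_{\delta'=\delta}\,h(\nu)$ \cite{CD}.
\item[(D)] Let $\tau$ be an irreducible representation of $K_v^0$. Let $P$ be a Paley--Wiener function of bounded type on $(\C^n)^{[F_v:\R]}$, invariant under $W=S_n^{[F_v:\R]}$. Then some $f\in C_c^\infty(G_v^0)$, supported in a fixed compact set, acts in each irreducible unitary $\pi$ as $P(\lambda_\pi)$ times the $\tau$-isotypic projector. Here $\lambda_\pi$ is the infinitesimal character. This is proved in \cite{De} for semisimple groups, and Fourier inversion handles the center.
\end{enumerate}
Blomer, Harcos, Maga and Mili\'cevi\'c \cite{BHMM} have constructed non-spherical localizers on $\GL_n(\R)$ from a theorem of the same kind as (D), and the next step is akin to theirs.

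\subsection{The bound \eqref{upper} for all $\delta$}
Fix $v$, $\delta$ and $\mu$. Let $\tau$ be a $K_v^0$-constituent of the lowest $K_v$-type of $\pi_{\delta,\mu}$. Let $\lambda_0$ be the infinitesimal character of $\pi_{\delta,\mu}$, arranged with decreasing real parts in each factor $\C^n$. Let $\xi$ equal $(\frac{n-1}2,\dots,\frac{1-n}2)$ in each factor. We claim that, if a tempered $\pi$ contains $\tau$ and $\lambda\in W\lambda_\pi$, then
\begin{equation}\label{barrier}
\|\Re(\lambda_0-\lambda)\|\ll s,\qquad[\pi:\tau]\ll s^C,\qquad\text{where }s=C+\langle\xi,\Re(\lambda_0-\lambda)\rangle\geq1.
\end{equation}

A decreasing vector exceeds each of its rearrangements by a non-negative combination of positive roots, and $\langle\xi,\cdot\rangle\asymp\|\cdot\|$ on such combinations. So we may assume that $\Re\lambda$ is decreasing. Let $\mathbf k$ and $\mathbf k'$ be the decreasing lists of the integers $k$ in $\delta$ and $\delta_\pi$, padded with zeros to length $\lfloor n/2\rfloor$ if $v$ is real. Then $s=\langle\xi,\mathbf k-\mathbf k'\rangle+O(1)$, with $\xi$ cut to the same length.

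By Frobenius reciprocity, $[\pi:\tau]$ is at most the number of weights $\mathbf j$ of $\tau$, counted with multiplicity, such that $\mathbf j=\mathbf k'$ if $v$ is complex, and $|j_i|\geq k_i'$ for all $i$ if $v$ is real. In the real case we may assume all $j_i\geq0$, at the cost of a bounded factor and of conjugating $\tau$ by $\mathrm O(n)$. The highest weight $\mathbf k^*$ is then, up to $O(1)$, either $\mathbf k$ or $\mathbf k$ with its last sign changed. Write
\[
\mathbf k-\mathbf k'=(\mathbf k-\mathbf k^*)+(\mathbf k^*-\mathbf j)+(\mathbf j-\mathbf k').
\]
Up to $O(1)$, each summand lies in the cone spanned by the positive roots of $K_v^0$ and, for real $v$, the coordinate vectors. On this cone $\langle\xi,\cdot\rangle\asymp\|\cdot\|$, so each summand is $O(s)$. By the Poincar\'e--Birkhoff--Witt theorem, the weights within $O(s)$ of $\mathbf k^*$ have total multiplicity $O(s^C)$. This proves \eqref{barrier}.

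For a large constant $B$ put
\[
x_w(\lambda)=\Phi(w\lambda-\lambda_0)\,e^{B\langle\xi,w\lambda-\lambda_0\rangle},\qquad P_k=\sum_{w\in W}x_w^k\quad(1\leq k\leq|W|).
\]
Let $f_k$ be the function given by (D) for $P_k$, convolved with the projector onto a line in $\tau$. If $\pi=\pi_{\delta,\nu}$ is unitary and all $|\Im(\nu_j-\mu_j)|\leq1$, then \eqref{Phi} and \eqref{newton} give $\max_k\|\pi(f_k)\|\gg1$.

On tempered $\pi$ containing $\tau$, \eqref{barrier} gives $x_w(\lambda_\pi)\ll(1+\|w\lambda_\pi-\lambda_0\|)^{-N}$. By \eqref{density}, the tempered representations with infinitesimal character within distance $1$ of a point $\lambda$ have measure $O(\prod_j(1+|\lambda_j|)^{n-1})$. Hence
\[
\|f_k\|_2^2=\int|P_k(\lambda_\pi)|^2\,[\pi:\tau]\,d\pi\ll c(\delta,\mu)^{n-1}.
\]
The derivatives of $f_k$ are polynomially bounded, as in Lemma \ref{test}. Take products over $v$, integrate over $A$ and apply \eqref{HS}. The proof of \eqref{upper} now goes through for $\cS=\cD$.

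\subsection{Proof of Theorem \ref{full}}
Fix $R$ and $X_0$, and follow the proof of \eqref{asymp} with $\cS=\cD$ as far as \eqref{rest}. By (CD) and \eqref{LM}, both $E_\delta(h_\mu)$ and $E_\delta(H_\mu)$ are $o(q^n)$ as $q\to\infty$, for each $(\delta,\mu)$. By \eqref{upper} and \eqref{decay}, they are $O_R(q^nc(\delta,\mu)^{n+1})$ uniformly. With $B=n+3$, dominated convergence shows that \eqref{rest} is $X^{n+3}o(q^n)$.

Section \ref{sum} now gives \eqref{final} with $o(1)$ in place of $Q^{-\theta}e^{CR}X_0^C$. Therefore
\[
\limsup_{Q\to\infty}\big|Q^{-n-1}|\FF_\cD(Q)|-\mathscr C_\cD\big|\ll R^{-1}+X_0^{-1/8},
\]
and we let $R$ and $X_0$ tend to infinity.\qed

\end{document}
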